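\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newcommand{\E}{\mathbf{E}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\alg}{\mathrm{ALG}}
\newcommand{\opt}{\mathrm{OPT}}

\title{The Optimal Ratio of Fractional Fully Online Matching:\\ An Explicit Solution}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the optimal competitive ratio $\Gamma^*$ of fractional matching in the fully online model, where every vertex arrives online and leaves at a deadline. Huang, Tang, Wu, and Zhang (2026) placed it between $0.599$ and $0.6132$. We show that $\Gamma^*$ is given by an explicit delay differential equation with one free scalar parameter, that it is the same on bipartite and general graphs, and that $0.6063\le\Gamma^*<0.6065$. For every $\eta>0$, the ratio $\Gamma^*-\eta$ is achieved by solving one linear program per deadline, in polynomial time given a table that does not depend on the instance. The algorithm hedges each dual variable against future price movements. The matching hard instance is driven by a random walk.
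\end{abstract}

\section{Introduction}

Online matching asks how much of an optimal matching can be secured when the graph is revealed over time and decisions cannot be withdrawn. In the one-sided model of Karp, Vazirani, and Vazirani~\cite{KVV}, the answer for fractional algorithms is $1-1/e$, and \textsc{Water-Filling} attains it~\cite{KP}. In the fully online model of Huang et al.~\cite{HKTWZZ}, every vertex arrives online and stays until a deadline, as riders and drivers do. An edge can be used only while both of its endpoints are present.

Huang, Tang, Wu, and Zhang~\cite{HTWZ} study the fractional version of this model. They prove that \textsc{Water-Filling} has ratio exactly $2-\sqrt2$. They reach $0.599$ by matching eagerly at history-dependent prices (the conference version~\cite{TZ} reports $0.6$), and they show that no algorithm beats $0.6132$. The lower bound comes from a factor-revealing linear program and the upper bound from an unrelated instance, so neither indicates where the truth lies.

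\begin{center}
\textsf{What is the optimal ratio, and what does an optimal algorithm look like?}
\end{center}

Our answer is an initial value problem. For a target ratio $\Gamma$, put
\[
c=1-\Gamma,\qquad \gamma=1+\ln c,\qquad
\phi_\Delta(t)=t+(1-t)\bigl(\ln(1-t)-\Delta\bigr)\quad(\Delta\ge0).
\]
Given $\eps\in(0,\gamma]$, we build a continuously differentiable convex function $\Phi$ from three arcs. It follows $\phi_0$ up to a point $t_0$, and then its tangent line up to a point $t_1$. These two points are fixed by a tangency condition given in Section~\ref{sec:construction}. After $t_1$ it solves
\begin{equation}\label{eq:ode}
\Phi''=\frac{(\Phi')^3}{h(\Phi)\,\bigl(\eps+\ln(1+z/c)\bigr)},\qquad
z=\frac{\Phi+(c-t)\Phi'}{1-\Phi'},\qquad h(z)=(c+z)\Phi'.
\end{equation}
The last identity defines $h$ along all three arcs. Since $\Phi<z$, the value $h(\Phi)$ comes from an earlier part of the curve. We stop at the first $t_2\ge t_1$ where $\Phi$ is tangent to one of the curves $\phi_\Delta$. The pair $(\Gamma,\eps)$ is \emph{good} if this happens with $\eps+\Delta\le\gamma$.

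\begin{theorem}\label{thm:main}
The optimal competitive ratio $\Gamma^*$ of fractional fully online matching is attained, is the same on general and on bipartite graphs, and satisfies
\[
0.6063\le\Gamma^*<0.6065 .
\]
A number $\Gamma\in[0.6063,0.6065]$ is at most $\Gamma^*$ if and only if $(\Gamma,\eps)$ is good for some $\eps$.
\end{theorem}

The parameters have an economic meaning. The number $\gamma$ is the capacity that a vertex has to spare in the one-sided model when it aims at $\Gamma$ instead of $1-1/e$. In the fully online model, the vertex spends $\eps$ of it to cover neighbors that arrived earlier, and $\Delta$ to be less of a burden on neighbors that arrive later. Numerically, the optimum has $\eps\approx0.042$ and $(t_0,t_1,t_2)\approx(0.025,0.04,0.31)$; the proofs do not use these estimates. We do not have a closed form for $\Gamma^*$.

Our algorithm keeps the price interpretation of~\cite{HTWZ} and its distinction between the earlier and the later endpoint of an edge. However, it commits nothing at arrivals, and it fixes neither the prices nor the dual variables. It only ensures that, whatever the current prices are, a suitable dual solution is affordable.

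\begin{theorem}\label{thm:lp}
For every $\eta>0$, there is a deterministic $(\Gamma^*-\eta)$-competitive algorithm on general graphs that solves one linear program per deadline of the bipartite double cover. It runs in time polynomial in the number of vertices and in $1/\eta$, given oracle access to a table that does not depend on the instance.
\end{theorem}

\paragraph{Hardness Results.}
In our hard instance, the two sides of a bipartite graph have prices $\theta$ and $1-\theta$, where $\theta$ is a random walk. From any algorithm that does well on it, we extract a convex function that obeys a family of integral inequalities. A maximum principle then shows that the solution of~\eqref{eq:ode} dominates every such function. The upper bound also applies to randomized integral algorithms. Whether they can attain $\Gamma^*$ remains open.

\subsection{Further Related Work}

Earlier upper bounds in this model were $0.6317$~\cite{HKTWZZ} and $0.6297$~\cite{EKLS}. If decisions must be made at arrivals, the optimal fractional ratio is about $0.526$. The algorithm is due to Wang and Wong~\cite{WW} and the matching bound to Tang~\cite{Tang}. Our hardness proof shares Tang's strategy of recovering a convex function from the assumption that a good algorithm exists.

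Assadi, Jiang, and Xiang~\cite{AJX} use product labels, together with a random walk and its reflection on the two sides of a graph, in their lower bound for streaming and preemptive matching. Our instance has the same two ingredients. Kesselheim, Molinaro, Patton, and Singla~\cite{KMPS} analyze online algorithms through minimax and running maxima of martingales. The martingales that we use are those of Az\'ema and Yor~\cite{AY}, whose role as hedges for a running maximum goes back to Hobson~\cite{Hobson}.

\section{Preliminaries}

An instance is a finite sequence of arrivals and deadlines. A vertex is \emph{available} between its arrival and its deadline. On arrival it reveals its edges to the available vertices. The algorithm may increase $x_{uv}$ while $u$ and $v$ are available, subject to $x_u=\sum_v x_{uv}\le1$. Its value is $\alg=\sum_{uv} x_{uv}$, and $\opt$ is the value of a maximum fractional matching. By taking expectations, we may assume that algorithms are deterministic. By weak duality, if $\alpha\ge0$ and $\alpha_u+\alpha_v\ge\Gamma$ on every edge, then $\sum_u\alpha_u\ge\Gamma\cdot\opt$.

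Throughout, $0.6063\le\Gamma\le0.6065$. Hence $0.3935\le c\le0.3937$ and $0.0673<\gamma<0.0679$.

\paragraph{Tangents.}
Let $\phi$ be continuous, convex, and nondecreasing, with $\phi(0)=0$. Let $\ell(x)=rx-g$ support $\phi$ at a point $t<1$. Assume that $q=c+\phi(t)-t$ is positive and that $\ell(1)\le\Gamma$. Then $r<1$, and $\ell$ meets the line $x\mapsto x-c$ at the point $(c+z,z)$, where
\[
z=\phi(t)+\frac{rq}{1-r}=\frac{cr-g}{1-r}.
\]
Define
\[
h(y)=\sup_{t'<c+y}\frac{y-\phi(t')}{1-t'/(c+y)},\qquad
S_\phi(t,y)=\min_{0\le t'\le t}\frac{y-\phi(t)}{y-\phi(t')}\Bigl(1-\frac{t'}{c+y}\Bigr)\quad\text{for }y>\phi(t),
\]
and set $S_\phi(t,y)=0$ for $y\le\phi(t)$.

The ratio $(y-\ell(t'))/(c+y-t')$ is nonincreasing in $t'$ if $y\le z$, and increasing if $y>z$. So for $y\le z$ the supremum defining $h$ is attained at some $t'\le t$. Moreover, $S_\phi=(y-\phi(t))/h(y)$ for $\phi(t)<y\le z$, and $S_\phi=1-t/(c+y)$ for $y>z$. On $(0,z]$, the function $h$ is increasing and locally Lipschitz, and $h(y)\ge y$. Also $h(z)=r(c+z)=z+g$, in agreement with~\eqref{eq:ode}.

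The central quantity is
\begin{equation}\label{eq:D}
D_\phi(t)=\int_0^\infty\Bigl(1-\frac{t}{c+y}-S_\phi(t,y)\Bigr)\dd y
=z-t\ln\Bigl(1+\frac zc\Bigr)-\int_{\phi(t)}^z\frac{y-\phi(t)}{h(y)}\dd y .
\end{equation}
We also write
\[
K=\int_{\phi(t)}^z\frac{\dd y}{h(y)},\qquad J=\int_{\phi(t)}^z\frac{y+g}{h(y)}\dd y-z .
\]
On intervals where $\phi$ is twice differentiable, the terms containing $z'$ cancel when we differentiate~\eqref{eq:D}. This leaves
\begin{equation}\label{eq:der}
D'=rK-\ln\Bigl(1+\frac zc\Bigr),\qquad D''=\phi''K-\frac{r^2}{h(\phi)},\qquad tD'-D=J .
\end{equation}

\paragraph{Profiles.}
Let $s(t)=\phi(t)+(1-t)\phi'(t-)$ be the value at $1$ of the left tangent at $t$, with $s(0)=0$. We call $\phi$ a \emph{profile} if $s(t)\le t$ on its domain. Equivalently,
\[
\Delta_\phi(t)=\frac{\phi_0(t)-\phi(t)}{1-t}
\]
is nondecreasing. The curve $\phi_\Delta$ through $(t,\phi(t))$ has $\Delta=\Delta_\phi(t)$, and it is tangent to $\phi$ from the left exactly when $s(t)=t$.

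For $\eps>0$ and $T\le1/2$, a profile on $[0,T]$ is \emph{$\eps$-feasible} if
\[
\Delta_\phi(T)\le\gamma-\eps\qquad\text{and}\qquad D_\phi(t)\le\eps t\quad\text{for }0<t\le T.
\]
The first condition gives $\phi\ge\phi_{\gamma-\eps}$, and hence $q\ge c-e^{\gamma-\eps-1}>0$.

\paragraph{Martingales.}
Unless stated otherwise, a Brownian motion $P$ is stopped at $0$ and $1$. Its running minimum and maximum at time $\tau$ are $m_\tau$ and $M_\tau$, and $M=M_\infty$. We use standard martingale theory~\cite{RY} and the following fact~\cite{AY,CEO}: if $f$ is bounded and Borel with primitive $F$, then $F(m_\tau)+f(m_\tau)(P_\tau-m_\tau)$ is a martingale.

\begin{lemma}\label{lem:stage}
Let $\phi$ and $t$ be as in the paragraph on tangents. Let $P$ be a Brownian motion started at $t$ and stopped at $0$ and at $b\in(t,1]$. Let $X$ be a continuous martingale with $X_0=\phi(t)$, and with $X\le\phi(P)$ whenever $P\le t$. Put $Y=\sup_\tau\max\{X_\tau,P_\tau-c,0\}$. Then
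\[
\Pr[Y<y]\le S_\phi(t,y)\qquad\text{for }0<y\le b-c .
\]
Equality holds for $X=\phi(m)+\phi'(m-)(P-m)$. For this $X$ and $b=1$, we have $\E Y=D_\phi(t)+t\ln(1/c)$.
\end{lemma}

\begin{proof}
The case $y\le\phi(t)$ is trivial. Otherwise let $t'$ attain the minimum in $S_\phi(t,y)$. For $Y<y$ to hold, $P$ must reach $t'$ before $X$ reaches $y$, and must then reach $0$ before $c+y$. By optional stopping for $y-X$, the first event has probability at most $(y-\phi(t))/(y-\phi(t'))$. The second has conditional probability $1-t'/(c+y)$.

Now take the particular $X$. The line $L$ through $(t',\phi(t'))$ and $(c+y,y)$ lies below $\phi$ on $[0,t]$, by the choice of $t'$. While $m>t'$ we have $X\ge L(P)$, so $P$ cannot reach $c+y$ before $X$ reaches $y$. When $P$ first reaches $t'$, we have $X=\phi(t')$. Afterwards $X\le\max\{L(P),\phi(t')\}$, so $X$ cannot reach $y$ before $P$ reaches $c+y$. Thus equality holds. Since $Y\le\Gamma$, integrating over $y$ gives $\E Y$.
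\end{proof}

\section{The Optimal Profile}

The hard instance will produce a feasible profile on $[0,0.41]$, while the algorithm will need one on $[0,1/2]$. This section connects both to equation~\eqref{eq:ode}.

\subsection{Construction}\label{sec:construction}

Fix $\eps\in(0,\gamma]$. For $0<a\le0.1$, let $\phi^a$ follow $\phi_0$ on $[0,a]$, and then follow its tangent until the tangent meets $x\mapsto x-c$. Let $\psi(a)$ be the maximum of $D_{\phi^a}(t)-\eps t$ over the linear part.

The function $\psi$ is continuous. It is negative for small $a$, because $D'\le r\ln(z/\phi)=O(a\ln(1/a))$. On $\phi_0$ we have $g=r-1+e^{-r}$ and $z\le cr$ for $t\le0.1$, so $h(y)\ge y+3y^2$ in this range. Then~\eqref{eq:D} gives $D_{\phi_0}(0.1)>0.007$, and so $\psi(0.1)>0$.

\emph{We let $t_0$ be the first zero of $\psi$, and $t_1$ the point attaining $\psi(t_0)$.} On the linear part, $D$ is strictly concave and is negative at the right end, so $t_1$ is unique and is not that end. By the minimality of $t_0$, we have $D\le\eps t$ along all of $\phi^{t_0}$. Hence
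\[
D(t_1)=\eps t_1\qquad\text{and}\qquad D'(t_1)=\eps .
\]

Let $\Phi=\phi^{t_0}$ on $[0,t_1]$, and continue by~\eqref{eq:ode}. As long as $q>0$ and $r<1$, we have $\Phi<z$. On a short interval, the equation therefore uses only known values of $h$, and it is an ordinary equation with a Lipschitz right-hand side. Substituting~\eqref{eq:ode} into~\eqref{eq:der} gives $(D'-\eps)'=(\Phi''/r)(D'-\eps)$. Consequently,
\begin{equation}\label{eq:tight}
D_\Phi(t)=\eps t\quad\text{and}\quad J(t)=0\qquad\text{on the third arc.}
\end{equation}
Up to $t_2$ we have $s(t)\le t$, so $\Phi$ is a profile.

\begin{lemma}\label{lem:stop}
If $\Phi$ is a profile on $[0,T]$ and $\Delta_\Phi(T)\le\gamma-\eps$, then $T<0.41$.
\end{lemma}

\begin{proof}
Suppose not, and evaluate everything at $t=0.41$. Since $\phi_\gamma\le\Phi\le\phi_0$, we have $0.0586<\Phi<0.0987$. The first two arcs stay below $0.041$, so $t$ lies on the third arc and $J=0$. We show that $J<0$.

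Write $x=y-\Phi$, which ranges over $[0,rq/(1-r)]$. Taking $t'=t$ in the definition of $h$ gives $(y+g)/h(y)\le r(1+q/x)$, because $y+g\le r(c+y)$. Taking $t'=0$ gives $(y+g)/h(y)\le rt/\Phi$. Integrating the smaller of these bounds yields
\[
J\le rq\ln\frac{r(t-\Phi)}{(1-r)\Phi}-\Phi .
\]
Here $r\le(0.41-\Phi)/0.59<0.5956$, so the logarithm is below $2.2$. Also $q\le\Phi-0.0163$, so the AM--GM inequality gives
\[
\frac{rq}{\Phi}\le\frac{0.4263-\Phi-0.006683/\Phi}{0.59}<0.45 .
\]
Thus $J<0$.
\end{proof}

\subsection{Extremality}

\begin{lemma}\label{lem:max}
If there is an $\eps$-feasible profile $\phi$ on $[0,0.41]$, then $(\Gamma,\eps)$ is good, and $\phi\le\Phi$ on $[0,t_2]$.
\end{lemma}

\begin{proof}
Take any $T\le0.41$ such that $\Phi$ is defined on $[0,T]$. Suppose that $\delta=\max_{[0,T]}(\phi-\Phi)$ is positive. Note first that $t_1<0.41$: on the second arc, the function $\Phi$ has $z<0.041$, so $D\le z-t\ln(1+z/c)<0$ if $t\ge c+z/2$; and if $0.41\le t<c+z/2$, then $K\le(z-\Phi)/\Phi<1/2$ while $z\ge0.37r$, so $D'<0$. Neither is possible at $t_1$. We may therefore assume $T\ge t_1$.

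The difference $\phi-\Phi$ is nonpositive on $[0,t_0]$ and convex on $[t_0,t_1]$. So $\delta$ is attained at some $t\ge t_1$. For $t'\le t$ and $y>\phi(t)$,
\[
\frac{y-\phi(t)}{y-\phi(t')}\le\frac{y-\Phi(t)-\delta}{y-\Phi(t')-\delta}\le\frac{y-\Phi(t)}{y-\Phi(t')} .
\]
Hence $S_\phi(t,y)\le S_\Phi(t,y)$ for all $y$, with strict inequality for $\Phi(t)<y<\phi(t)$. By~\eqref{eq:D} and~\eqref{eq:tight}, we get $D_\phi(t)>\eps t$, a contradiction.

So $\Phi\ge\phi\ge\phi_{\gamma-\eps}$ for as long as the construction runs within $[0,0.41]$. There $q$ is bounded away from zero and $r<0.7$, so the solution can be continued until $t_2$ or $0.41$. Lemma~\ref{lem:stop} excludes the latter. Finally, $\Delta_\Phi(t_2)\le\Delta_\phi(t_2)\le\gamma-\eps$.
\end{proof}

\subsection{Extending the Profile}

We next show that no further arc of~\eqref{eq:ode} is needed after $t_2$.

\begin{lemma}\label{lem:cross}
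Let $\phi$ be a profile on $[0,t]$, where $0<t\le1/2$ and $\Delta=\Delta_\phi(t)<\gamma$. Take $\ell$ to be the tangent of $\phi_\Delta$ at $t$.
\begin{enumerate}
\item[(i)] If $r<0.095$, then $J>0$.
\item[(ii)] If $J=0$ and $D_\phi(t)\le\gamma t$, then $K\,h(\phi(t))<r^2(1-t)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\phi$ for $\phi(t)$. We have
\[
r=\Delta-\ln(1-t)<0.77,\qquad 1-t\ge e^{-r},\qquad g=r-t,\qquad q=c-r(1-t).
\]
Since $\phi_0'$ is convex, $\phi\le rt/2$, and hence $\phi\le g$.

(i) The profile lies above $\max\{0,\ell\}$. Hence $h(y)\le y/\kappa$ for $y\le z$, where $\kappa=1-g/(rc)$. Since $z/\kappa=z+g/(1-r)$,
\[
J\ge\kappa\Bigl(g\ln\frac z\phi-\phi-\frac g{1-r}\Bigr)\ge\kappa g\Bigl(\ln\frac z\phi-1-\frac1{1-r}\Bigr).
\]
From $\phi\le rt/2$ and $t<0.0907$ we get $z/\phi\ge(2c/t-1)/(1-r)>7.67/(1-r)$. So the last bracket is positive.

(ii) By (i), we have $r\ge0.095$.

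\emph{Case 1: $r\ge0.33$.} Since $h$ is increasing, $Kh(\phi)\le z-\phi=rq/(1-r)$. This is below $r^2(1-t)$ exactly when $(1-t)r(2-r)>c$. The function $e^{-r}r(2-r)$ is log-concave and exceeds $0.396$ at both $0.33$ and $0.77$, so the inequality holds.

\emph{Case 2: $0.095\le r\le0.33$.} Here $g\ge r-1+e^{-r}\ge cr^2$, so $z\le cr$. Since $J=0$,
\[
rK=\frac{D_\phi(t)}t+\ln\Bigl(1+\frac zc\Bigr)\le\gamma+\ln(1+r)\le0.084+\frac r{1.2}.
\]
The profile lies above $\phi_\Delta$, and $\phi_\Delta''\ge1$. Using also $t\le r$, we get for $t'\le t$ that
\[
\phi(t)-\phi(t')\le r(t-t')-\tfrac12(t-t')^2\le\tfrac12(r^2-t'^2).
\]
Therefore
\[
h(\phi)\le\max_{t'<c}\frac{r^2-t'^2}{2(1-t'/c)}=\frac{r^2}{1+\sqrt{1-r^2/c^2}} .
\]
It remains to check that $0.084+r/1.2<re^{-r}\bigl(1+\sqrt{1-r^2/c^2}\bigr)$. The right side is concave, being the product of an increasing and a decreasing positive concave function. At $r=0.095$ the left side is below $0.164$ and the right side is above $0.170$. At $r=0.33$ they are $0.359$ and more than $0.366$.
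\end{proof}

\begin{lemma}\label{lem:extend}
Let $\phi$ be $\eps$-feasible on $[0,T]$, and continue it by $\phi_\Delta$ with $\Delta=\Delta_\phi(T)$. If $J(T+)\le0$, the result is $\eps$-feasible on $[0,1/2]$. In particular, every good pair gives an $\eps$-feasible profile on $[0,1/2]$.
\end{lemma}

\begin{proof}
The result is convex because $s(T)\le T$. On the new arc, \eqref{eq:der} gives
\[
(D/t)'=J/t^2\qquad\text{and}\qquad J'=t\Bigl(\frac K{1-t}-\frac{r^2}{h(\phi)}\Bigr).
\]
Suppose that $J$ becomes positive, and let $t$ be the infimum of the points where it is. Then $J(t)=0$ and $D(t)\le\eps t$. Lemma~\ref{lem:cross} gives $J'(t)<0$, a contradiction. So $D/t$ is nonincreasing on the new arc.

For a good pair, apply this to $\Phi$ with $T=t_2$, using~\eqref{eq:tight} and Lemma~\ref{lem:stop}.
\end{proof}

\section{An Optimal Algorithm}

\begin{lemma}[Positive Part of Theorems~\ref{thm:main} and~\ref{thm:lp}]\label{lem:positive}
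Suppose that there is an $\eps$-feasible profile on $[0,1/2]$. Then for every $\eta>0$ there is a $(\Gamma-\eta)$-competitive algorithm on general graphs, with the running time stated in Theorem~\ref{thm:lp}.
\end{lemma}

It suffices to treat bipartite graphs. Given a general graph, replace each vertex $v$ by two copies $v',v''$ that arrive consecutively and depart consecutively. Replace each edge $uv$ by $u'v''$ and $u''v'$. This doubles $\opt$, and $x_{uv}=(x_{u'v''}+x_{u''v'})/2$ is a feasible online solution with half the value.

\subsection{The Dual Value of a Vertex}

Let $\phi$ be the given profile, and let $\Delta=\Delta_\phi(1/2)$. Continue $\phi$ by $\phi_\Delta$ up to $t=\Gamma$, and then by its tangent, which ends at $(1,\Gamma)$. Now $\phi(t)\ge t-c$ on $[0,1]$. The function $s$ is nondecreasing and left-continuous, and $s(t)\le\min\{t,\Gamma\}$.

For $\sigma\in[0,\Gamma]$, let $\ell_\sigma$ be the line through $(1,\sigma)$ with slope $\max_{t<1}(\sigma-\phi(t))/(1-t)$. It supports $\phi$, and $\ell_{s(p)}$ is the left tangent at $p$. For fixed $p$, the map $\sigma\mapsto\ell_\sigma(p)$ is concave with a maximum at $s(p)$. It is therefore nondecreasing on $[0,s(p)]$.

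\paragraph{States.}
A \emph{state} is a pair $(\lambda,\sigma)\in[0,\Gamma]^2$. A vertex in this state promises that its final dual value will be at least $\lambda$. It assumes that its earlier available neighbors have promised at least $\Gamma-\sigma$. To \emph{update} the state at a price $p\in[0,1]$, we set, in this order,
\[
\sigma\gets\min\{\sigma,s(p)\},\qquad\lambda\gets\max\{\lambda,\ \Gamma-s(1-p),\ \ell_\sigma(p)\}.
\]
The \emph{value} of a state at price $p$ is the expected final promise when the price follows a Brownian motion from $p$ and the state is updated continuously:
\[
N(p,\lambda,\sigma)=\E\max\Bigl\{\lambda,\ \Gamma-s(1-M),\ \sup_\tau\ell_{\min\{\sigma,s(m_\tau)\}}(P_\tau)\Bigr\}.
\]
The process inside the supremum is an Az\'ema--Yor martingale.

\begin{lemma}\label{lem:N}
\begin{enumerate}
\item[(a)] $N$ is nondecreasing in each argument and $1$-Lipschitz in $\lambda$, and $\lambda\le N\le\Gamma$. Updating at $p$ does not change the value at $p$.
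\item[(b)] If the price follows any continuous martingale in $[0,1]$ and the state is updated continuously, then the expected value at a stopping time equals the initial value.
\item[(c)] After an update at $p$, we have $N(p,\lambda,\sigma)\ge\Gamma-\ell_{\Gamma-\lambda}(1-p)$.
\item[(d)] $N(p,0,\Gamma)\le p$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) For monotonicity in $p$, couple two Brownian motions so that they stay ordered. All the claims then hold path by path.

(b) For Brownian motion this is the Markov property. A continuous martingale is a time-changed Brownian motion, and the updates depend only on the path traced.

(c) Apply the Az\'ema--Yor martingale to $1-P$, with $\Gamma-\lambda\le s(1-p)$ in the role of $\sigma$. It starts at $\ell_{\Gamma-\lambda}(1-p)$ and ends at $\min\{\Gamma-\lambda,s(1-M)\}$. So
\begin{equation}\label{eq:promise}
\Gamma-\ell_{\Gamma-\lambda}(1-p)=\E\max\{\lambda,\Gamma-s(1-M)\}\le N(p,\lambda,\sigma).
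\end{equation}

(d) Let $Y=\sup_\tau\max\{\ell_{s(m_\tau)}(P_\tau),P_\tau-c,0\}$. Since $\Gamma-s(1-M)\ge(M-c)_+$,
\[
N(p,0,\Gamma)\le\E Y+\E[\Gamma-s(1-M)]-\E(M-c)_+ .
\]
By~\eqref{eq:promise}, the second term equals $\Gamma-\phi(1-p)$. The third is the same expression for the extension of $\phi_0$ to $[0,1]$. Their difference is at most $\Delta p$.

For $p\le1/2$, Lemma~\ref{lem:stage} now gives $N(p,0,\Gamma)\le(\eps+\ln(1/c)+\Delta)p\le p$. For $p\ge1/2$, the chord of $\phi$ over $[1/2,1]$ gives $Y\le\phi(M)\le\Gamma-(0.905+\Delta)(1-M)$. Since $\E M=p-p\ln p$,
\[
N(p,0,\Gamma)\le\Gamma-(0.905+\Delta)(1-p+p\ln p)+\Delta p .
\]
This bound is below $0.492$ at $p=1/2$, and its derivative is below $1$ on $[1/2,1]$.
\end{proof}

Call $(\lambda,\sigma)$ \emph{safe} if $N(p,\lambda,\sigma')\ge\sigma'$ for all $p$ and all $\sigma'\le\min\{\sigma,s(p)\}$. A safe state stays safe when $\lambda$ increases or $\sigma$ decreases.

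\begin{lemma}\label{lem:birth}
For every $p$ there is a safe state $(\lambda,s(p))$ whose value at $p$ is at most $p$.
\end{lemma}

\begin{proof}
Write $N(p,\lambda)$ for $N(p,\lambda,\Gamma)=N(p,\lambda,s(p))$. We first show that for $t<p$ and any $\lambda$,
\begin{equation}\label{eq:up}
N(t,\lambda)\le t\quad\Longrightarrow\quad N(p,\lambda)\le p .
\end{equation}
The function $f(x)=\max\{\phi(x),\Gamma-s(1-x)\}$ is nondecreasing and right-continuous, and $f(1)=\Gamma$. Let $p'$ be the least $x\ge p$ with $f(x)\ge\lambda$. Run a Brownian motion from $p$ until it reaches $t$ or $p'$. If it reaches $t$, then $\lambda$ has not changed, and the value is at most $N(t,\lambda)\le t$. If it reaches $p'$, the value is at most $N(p',f(p'))=N(p',0)\le p'$. Lemma~\ref{lem:N}(b) gives~\eqref{eq:up}.

Now take the largest $\lambda$ with $N(p,\lambda)\le p$. If $\lambda=\Gamma$, the state is safe. Otherwise, apply~\eqref{eq:up} to every $\lambda'>\lambda$ and let $\lambda'\downarrow\lambda$. This gives $N(t,\lambda)\ge t$ for all $t\le p$.

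Given a price $x$ and $\sigma'\le\min\{s(p),s(x)\}$, put $t=\inf\{t':s(t')\ge\sigma'\}$. Then $s(t)\le\sigma'\le t\le\min\{p,x\}$. Therefore
\[
N(x,\lambda,\sigma')\ge N(t,\lambda,\sigma')=N(t,\lambda)\ge t\ge\sigma'.\qedhere
\]
\end{proof}

\subsection{The Algorithm}

A \emph{cover} $\pi$ gives each available vertex a price in $[0,1]$, with $\pi_u+\pi_v\ge1$ on every edge between available vertices. A \emph{plan} $\mathcal P$ gives each departed vertex a number $\alpha_u\in[0,\Gamma]$, and each available vertex a distribution over safe states $(\lambda_v,\sigma_v)$. It must satisfy the following on each edge $uv$.
\begin{enumerate}
\item[(P1)] If both endpoints have departed, then $\alpha_u+\alpha_v\ge\Gamma$.
\item[(P2)] If only $u$ has departed, then $\alpha_u+\E\lambda_v\ge\Gamma$.
\item[(P3)] If both are available and $u$ arrived first, their states can be coupled so that $\lambda_u+\sigma_v\ge\Gamma$.
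\end{enumerate}
Updating all states at a cover gives another plan. Indeed, (P3) persists because afterwards $\lambda_u\ge\Gamma-s(1-\pi_u)\ge\Gamma-s(\pi_v)$.

The \emph{cost} of a plan and the \emph{budget} of the algorithm are
\[
C(\mathcal P,\pi)=\sum_{u\text{ departed}}\alpha_u+\sum_{v\text{ available}}\E N(\pi_v,\lambda_v,\sigma_v),\qquad
B(\pi)=\alg+\sum_{v\text{ available}}(1-x_v)\pi_v .
\]

\paragraph{Hedged Matching.}
The algorithm does nothing at arrivals. At the $k$-th deadline, say that of $w$, let $n$ be the number of vertices seen so far, and put $d=\lceil6nk^2/\eta\rceil$. A \emph{grid cover} has prices that are multiples of $1/d$. A \emph{grid plan} has states whose coordinates are multiples of $\Gamma/d$. The algorithm chooses feasible amounts $y_v\ge0$ on the edges $wv$, together with a grid plan $\mathcal P$, to minimize
\begin{equation}\label{eq:lp}
\max_{\text{grid covers }\pi}\ \bigl(C(\mathcal P,\pi)-B(\pi)\bigr).
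\end{equation}
Here everything is evaluated after $y$ has been added and $w$ has departed. The algorithm then matches $y$.

\paragraph{Running Time.}
Problem~\eqref{eq:lp} is a linear program in polynomially many variables, including the couplings in (P3). The table in Theorem~\ref{thm:lp} lists the safe grid states and the values of $N$ on the grid, rounded up to multiples of $1/d$.

To separate, we must maximize a sum of functions of single prices over the grid covers. After we replace $\pi_v$ by $1-\pi_v$ on one side, the covers are defined by order constraints. In terms of the threshold indicators of the prices, this is a maximum-weight closure problem, which is solved by one minimum cut~\cite{Picard}. So the ellipsoid method solves~\eqref{eq:lp} in polynomial time.

\subsection{Analysis of Hedged Matching}

The key step is that a plan for one cover can be turned into a single plan for a random cover with the same mean.

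\begin{lemma}\label{lem:mix}
Let $\bar\pi=\sum_j\mu_j\pi^j$ be a convex combination of finitely many covers. For every plan $\mathcal P$ there is a plan $\mathcal P'$ with $\sum_j\mu_jC(\mathcal P',\pi^j)\le C(\mathcal P,\bar\pi)$.
\end{lemma}

\begin{proof}
Let $R$ be a reflecting Brownian motion started at $0$ and stopped at $1$. Give each excursion of $R$ an independent label $j$ with law $\mu$. During an excursion with label $j$, put $\Pi=\bar\pi+R(\pi^j-\bar\pi)$. This is Walsh's Brownian motion, and it is a continuous martingale because $\sum_j\mu_j(\pi^j-\bar\pi)=0$~\cite{BPY}. It is a cover at all times.

Draw the states from $\mathcal P$, independently of $\Pi$, and update them along $\Pi$. Let $\mathcal P'$ have the same $\alpha$, and let it consist of the laws of the states at the last zero of $R$. This is a plan: for (P3), use the original coupling and the same path at both endpoints.

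The label $j$ of the final excursion has law $\mu$ and is independent of these states. During that excursion, the price of $v$ stays between $\bar\pi_v$ and $\pi^j_v$. So the final $\sigma_v$ is the one obtained by updating the state of $\mathcal P'$ at $\pi_v^j$, while $\lambda_v$ can only grow. Hence $\sum_j\mu_jC(\mathcal P',\pi^j)$ is at most the expected final cost. By Lemma~\ref{lem:N}(b), that cost equals $C(\mathcal P,\bar\pi)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:positive}]
Let $\eta_k=\sum_{j\le k}\eta/(2j^2)<\eta$. We maintain the following invariant.
\begin{center}
\emph{After $k$ deadlines, every cover $\pi$ has a plan $\mathcal P$ with $C(\mathcal P,\pi)\le B(\pi)+\eta_k$.}
\end{center}

\emph{Arrival of $v$.} Given $\pi$, take a plan for its restriction to the old vertices, and update it at $\pi$. Give $v$ the state from Lemma~\ref{lem:birth} at price $\pi_v$. Every neighbor $u$ has $\lambda_u\ge\Gamma-s(\pi_v)$, so (P3) holds. The budget grows by $\pi_v$, and the cost by at most $\pi_v$.

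\emph{Deadline of $w$, for a fixed cover.} Let this be the $k$-th deadline, and let $\pi$ be a cover of the remaining vertices. Choose a feasible $y$ that maximizes $\sum_vy_v(1-\pi_v)$. By linear programming duality, there is $\pi'_w\in[0,1]$ with
\[
\sum_vy_v(1-\pi_v)=(1-x_w)\pi'_w+\sum_v(1-x_v)(1-\pi'_w-\pi_v)_+ ,
\]
where the sums run over the available neighbors of $w$. Put $\pi'_v=\max\{\pi_v,1-\pi'_w\}$ for these neighbors, and $\pi'_v=\pi_v$ for the other vertices. Then $\pi'$ is a cover before the departure. The old budget at $\pi'$ equals the new budget at $\pi$.

Take a plan for $\pi'$ from the invariant, update it at $\pi'$, and set $\alpha_w=\E N(\pi'_w,\lambda_w,\sigma_w)$. We check the edges at $w$.
\begin{itemize}
\item For a departed neighbor, (P1) follows from (P2) and $N\ge\lambda_w$.
\item For an available neighbor $v$ that arrived before $w$, safety and (P3) give $N\ge\sigma_w\ge\Gamma-\lambda_v$ under the coupling.
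\item For an available neighbor $v$ that arrived after $w$, the coupling has $\Gamma-\lambda_w\le\sigma_v\le s(\pi'_v)$. By Lemma~\ref{lem:N}(c),
\[
N\ge\Gamma-\ell_{\Gamma-\lambda_w}(1-\pi'_w)\ge\Gamma-\ell_{\Gamma-\lambda_w}(\pi'_v)\ge\Gamma-\ell_{\sigma_v}(\pi'_v)\ge\Gamma-\lambda_v .
\]
\end{itemize}
So we have a plan after the departure. Lowering the prices from $\pi'$ to $\pi$ does not increase its cost. Hence it satisfies $C\le B+\eta_{k-1}$ at $\pi$.

\emph{Deadline of $w$, for all covers at once.} Take any distribution over grid covers. Apply the previous step to its mean, and then apply Lemma~\ref{lem:mix}. Round each $\lambda$ up and each $\sigma$ down to the grid. This preserves safety and (P1)--(P3), and it costs at most $n/d$. Since $B$ is affine in $\pi$, the expectation of $C-B$ is at most $\eta_{k-1}+n/d$.

By the minimax theorem, the optimum of~\eqref{eq:lp} is at most $\eta_{k-1}+n/d$. Rounding the table adds at most $n/d$. Rounding an arbitrary cover up to the grid does not decrease $C$, and it adds at most $n/d$ to $B$. Since $3n/d\le\eta/(2k^2)$, the invariant is restored.

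At the end, no vertex is available. The invariant and (P1) give $\Gamma\cdot\opt\le\sum_u\alpha_u\le\alg+\eta$. Since $\opt\ge1$ whenever the graph has an edge, the lemma follows.
\end{proof}

\section{Tight Hardness}

\begin{lemma}[Hardness Part of Theorem~\ref{thm:main}]\label{lem:hard}
If some algorithm is $\Gamma$-competitive on bipartite graphs, then for some $\eps>0$ there is an $\eps$-feasible profile on $[0,0.41]$.
\end{lemma}

\subsection{From an Algorithm to Supermartingales}

Fix an even integer $k$. A \emph{node} is a finite sequence of coin flips, and $a\preceq b$ means that $a$ is a prefix of $b$. The flips drive a simple random walk $\theta$ on $\{0,1/k,\dots,1\}$, started at $1/2$ and absorbed at the ends. At a node $a$, the left side has price $\theta(a)$ and the right side has price $1-\theta(a)$.

\paragraph{Hard Instance.}
Fix a depth $H$. A \emph{type} $i$ consists of a side, an arrival node $a_i$, and a stopping rule. On each branch through $a_i$, the rule selects a departure node $b\succeq a_i$ of depth at most $H$. Let $I$ be a finite list of types that contains each type at least once.

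A \emph{point} is a tuple $\omega=(\omega_i)_{i\in I}$ with $\omega_i\in\{0,1\}^H$. Draw independent fair bits $\xi_1,\dots,\xi_H$. The \emph{branch} of $\omega$ is defined recursively: its $j$-th flip is
\[
\xi_j+\sum_i\omega_i(j)\pmod 2,
\]
where the sum is over the types that depart on this branch at a depth below $j$. A \emph{fiber} of type $i$ is a maximal set of points that differ only in $\omega_i$. The definition has two consequences.
\begin{enumerate}
\item[(H1)] For a fixed point, the first $j$ flips are determined by $\xi_1,\dots,\xi_j$. Given these bits, the next flip is fair.
\item[(H2)] For fixed $\xi$, the points of a fiber of type $i$ share their branch until $i$ departs. Afterwards they are spread equally over all continuations.
\end{enumerate}
The vertices are the fibers whose branch passes through their arrival node. In round $j=0,\dots,H$, the fibers that are at their arrival node arrive, and then those at their departure node depart. Two fibers on opposite sides are adjacent if they share a point and their windows overlap. The input through round $j$ depends only on $\xi_1,\dots,\xi_j$.

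\begin{lemma}\label{lem:super}
Suppose that some algorithm is $\Gamma$-competitive on bipartite graphs. Then for every node $a$ there are $[0,\Gamma]$-valued supermartingales $W^L_a$ and $W^R_a$ on the infinite subtree rooted at $a$, with $W^L_a(a)\le\theta(a)$ and $W^R_a(a)\le1-\theta(a)$, such that
\begin{equation}\label{eq:cover}
W^L_a(b)+W^R_{a'}(b')\ge\Gamma
\end{equation}
whenever $b,b'$ lie on one branch and $a,a'\preceq b,b'$.
\end{lemma}

\begin{proof}
Give each vertex the price $\pi_v$ of its side at its departure. If two adjacent vertices are available in round $j$, then $\E[\pi_u+\pi_v\mid\xi_1,\dots,\xi_j]=1$, by (H1) at their common point. Let $\Lambda$ be the number of fibers of each type, and let $p_i$ be the price of type $i$ at $a_i$. Then
\[
\E\,\alg=\E\sum_{uv}x_{uv}(\pi_u+\pi_v)\le\E\sum_v\pi_v=\Lambda\sum_{i\in I}\Pr[a_i]\,p_i .
\]

For each $\xi$, fix a minimum vertex cover of the graph; its size is $\opt$. Let $\beta_i(b)$ be the probability that a random fiber of type $i$ belongs to it, given that the fiber departs at $b$.

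Suppose that types $i,i'$ on opposite sides depart at nodes $b\preceq b'$, with $a_{i'}\preceq b$. Choose $(\xi,\omega)$ uniformly, conditioned on the branch of $\omega$ passing through $b'$. The two fibers through $\omega$ are adjacent. By (H2), conditioning on $b'$ rather than $b$ does not change the joint law of $\xi$ and the fiber of type $i$. Thus
\begin{equation}\label{eq:beta}
\beta_i(b)+\beta_{i'}(b')\ge1 .
\end{equation}
Competitiveness gives $\sum_{i\in I}\Pr[a_i]\bigl(\Gamma\,\E[\beta_i\mid a_i]-p_i\bigr)\le0$, where $\beta_i$ is evaluated at the departure node.

Averaging over repeated types preserves~\eqref{eq:beta}, and the multiplicities in $I$ are arbitrary positive integers. By the minimax theorem, there is therefore a single $[0,1]$-valued $\beta$ that satisfies~\eqref{eq:beta} and has $\Gamma\,\E[\beta_i\mid a_i]\le p_i$ for every type.

Fix a side and a node $a$. Assign to each $b\succeq a$ the reward $\min_i\Gamma\beta_i(b)$, over the types of this side that arrive at $a$ and can depart at $b$. Let $W_a$ be the value process of optimal stopping for this reward. It is a supermartingale that dominates the reward, so~\eqref{eq:cover} holds. Every stopping rule is a type, so $W_a(a)$ is at most the price at $a$. Finally, let $H\to\infty$ along a subsequence on which all values converge.
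\end{proof}

\subsection{From Supermartingales to a Profile}

\begin{proof}[Proof of Lemma~\ref{lem:hard}]
Let $V_k(p)$ be the infimum of $W_a(b)$, over both sides and all $a\preceq b$ such that the side has price $p$ at $b$. By the supermartingale property, $V_k$ is concave on the grid. Also $0\le V_k(p)\le\min\{p,\Gamma\}$.

Applying~\eqref{eq:cover} with the opposite process started at the current node gives the following.
\begin{equation}\label{eq:lock}
\text{Once a process $W_a$ has had price $p$, it stays at least $p-c$.}
\end{equation}
In particular $V_k(1)=\Gamma$. The linear interpolations of the $V_k$ are nondecreasing and $1$-Lipschitz. Along a subsequence of factorials $k$, they converge uniformly to some $V$. Put $\phi(t)=\Gamma-V(1-t)$ and $T=0.41$.

\emph{Step 1: $\phi$ is a profile.} Start at price $p$ and stop at $0$ or at $p'>p$. By~\eqref{eq:lock}, in the limit,
\[
V(p)\ge\frac p{p'}V(p')+\Bigl(1-\frac p{p'}\Bigr)(p-c).
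\]
Letting $p'\downarrow p$ gives $s(1-p)\le1-p$.

A left tangent at a point $t\le T$ is therefore at most $\phi_0(T)<0.0987$ at $T$, and at most $T$ at $1$. At $1-T$ it is below $0.194<\Gamma-T$. So $z<\Gamma-T$ whenever $t\le T$ and $q>0$.

\emph{Step 2: two processes.} Fix a rational $t\in(0,T]$ with $q>0$. For each $k$, choose a process $W$ and a node at which it has price $1-t$ and value at most $V_k(1-t)+1/k$. Start the process of the opposite side at this node, and let $P$ be its price. Stop when $P$ reaches $0$ or $1-T$, and let $Z^k$ be the value of the new process at that time. Then:
\begin{itemize}
\item $X^k=\Gamma-W$ is a bounded submartingale, with $X^k_0\ge\phi(t)-o(1)$ and $X^k\le\phi(P)+o(1)$.
\item $\E Z^k\le t$. By~\eqref{eq:cover} and~\eqref{eq:lock}, $Z^k$ is at least every earlier value of $\max\{X^k,P-c,0\}$.
\item $Z^k\ge V(1-T)-o(1)$ if $P$ stops at $1-T$.
\end{itemize}

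\emph{Step 3: passing to the limit.} Realize all these walks as the successive grid points visited by one Brownian motion, again called $P$, started at $t$ and stopped at $0$ and $1-T$. For rational $\tau\ge0$, let $X^k_\tau$ be the value at the first such visit at or after time $\tau$, or at the last visit if there is none. Pass to a subsequence on which $Z^k$ and all $X^k_\tau$ converge weakly in $L^2$, to $Z$ and $X_\tau$.

Weak limits preserve almost sure inequalities and the submartingale inequalities. The visit defining $X^k_\tau$ occurs by time $\tau+o(1)$ with probability tending to one. Since the augmented Brownian filtration is right-continuous, $X_\tau$ is adapted.

The right limits $X_{\tau+}$ form a submartingale with $X_{0+}\ge\phi(t)$ and $X_{\tau+}\le\min\{\phi(P_\tau),Z\}$. Replace it by the martingale part of its Doob--Meyer decomposition, which lies below it and starts at $\phi(t)$. This martingale is continuous because the filtration is Brownian. So Lemma~\ref{lem:stage} applies. With $Y$ as in that lemma,
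\[
Z\ge\min\{Y,\Gamma-T\}+(T-\phi(T))\cdot\mathbf 1[P\text{ stops at }1-T].
\]

\emph{Step 4: feasibility.} Take expectations, and use $z<\Gamma-T$:
\[
t\ge D_\phi(t)+t\ln\frac{1-T}c+\frac t{1-T}\bigl(T-\phi(T)\bigr)=D_\phi(t)+t\Bigl(\ln\frac1c+\Delta_\phi(T)\Bigr).
\]
Thus $D_\phi(t)\le\eps t$ with $\eps=\gamma-\Delta_\phi(T)$. By continuity, this holds for every $t\le T$ with $q>0$.

It remains to show that $\eps>0$, which also gives $q>0$ on all of $[0,T]$. Take $t=0.39<c$. The first integrand in~\eqref{eq:D} is then nonnegative, and it is positive for $y<\phi(t)$. So $\eps\ge0$, and $\eps=0$ forces $\phi(0.39)=0$. In that case $\gamma=\Delta_\phi(T)\ge\phi_0(0.39)/0.61>0.14$, which is false.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:lp}]
Label the vertices in order of arrival, so that there are countably many finite inputs. A sequence of algorithms whose ratios tend to $\Gamma$ has a subsequence whose decisions converge on every input. The limit is a $\Gamma$-competitive online algorithm. So optimal ratios are attained, and Lemma~\ref{lem:positive} also yields the ratio $\Gamma$ itself.

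For $\Gamma\in[0.6063,0.6065]$, Lemmas~\ref{lem:hard}, \ref{lem:max}, \ref{lem:extend}, and~\ref{lem:positive} show that each of the following statements implies the next.
\begin{enumerate}
\item Some algorithm is $\Gamma$-competitive on bipartite graphs.
\item For some $\eps$, there is an $\eps$-feasible profile on $[0,0.41]$.
\item For some $\eps$, the pair $(\Gamma,\eps)$ is good.
\item For some $\eps$, there is an $\eps$-feasible profile on $[0,1/2]$.
\item Some algorithm is $\Gamma$-competitive on general graphs.
\end{enumerate}
The last statement implies the first, so all five are equivalent. They hold at $0.6063$ by Lemma~\ref{lem:low}, and they fail at $0.6065$ by Lemma~\ref{lem:high}. This proves Theorem~\ref{thm:main}. Theorem~\ref{thm:lp} is Lemma~\ref{lem:positive} at $\Gamma=\Gamma^*$.
\end{proof}

\appendix
\section{Numerical Bounds}

Both certificates are piecewise linear, apart from one initial arc. Let $t_j$ be a breakpoint, and let $y$ lie between the values of $z$ for the two adjacent pieces. Then $t_j$ attains the supremum defining $h(y)$, so
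\begin{equation}\label{eq:fan}
\frac1{h(y)}=\frac{1-\rho_j}{y-\phi(t_j)}+\frac{\rho_j}{c+y},\qquad\rho_j=\frac{t_j}{c+\phi(t_j)} .
\end{equation}
All integrals below are therefore elementary. In the tables, the breakpoints and slopes are exact. The other columns are rounded evaluations of these closed forms.

\subsection{The Lower Bound}

\begin{lemma}\label{lem:low}
For $\Gamma=0.6063$ and $\eps=0.042$, there is an $\eps$-feasible profile on $[0,1/2]$.
\end{lemma}

\begin{proof}
Let $\phi$ follow $\phi_0$ until its slope is $0.025$. Let it then follow the pieces of Table~\ref{tab:low} up to $T=0.31$.

\begin{table}[ht]
\centering
\begin{tabular}{cccc}
\hline
start of piece & slope & maximizer & $10^6\cdot\max(\widetilde D-\eps t)$\\
\hline
$1-e^{-0.025}$ & 0.025 & 0.0389 & $-7.8$\\
0.0601 & 0.040 & 0.0794 & $-2.3$\\
0.1025 & 0.060 & 0.1221 & $-2.8$\\
0.1430 & 0.085 & 0.1606 & $-2.3$\\
0.1781 & 0.115 & 0.1929 & $-1.9$\\
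0.2075 & 0.150 & 0.2200 & $-1.7$\\
0.2323 & 0.190 & 0.2429 & $-2.5$\\
0.2535 & 0.235 & 0.2627 & $-3.1$\\
0.2720 & 0.285 & 0.2802 & $-4.4$\\
0.2877 & 0.335 & 0.2946 & $-2.5$\\
0.3005 & 0.380 & 0.3059 & $-5.0$\\
\hline
\end{tabular}
\caption{The certificate for $\Gamma=0.6063$.}\label{tab:low}
\end{table}

Each line has value at $1$ no larger than the start of its piece, so $\phi$ is a profile. On the initial arc, $g\le r^2/2$ gives
\[
\frac1z-\frac1{h(z)}=\frac{g(1-r)^2}{r(cr-g)(c-g)}\le\frac1{2c^2}<3.23 .
\]
Let $\widetilde D\ge D_\phi$ be obtained from~\eqref{eq:D} by using $1/y-3.23$ for $1/h(y)$ in this range, and~\eqref{eq:fan} beyond it.

On each piece, $\widetilde D-\eps t$ is concave. Its maximum is at the point where $rK=\eps+\ln(1+z/c)$, with the same substitution in $K$. Table~\ref{tab:low} shows that every maximum is negative. On the initial arc, $D_\phi/t$ is increasing by Lemma~\ref{lem:cross}(i), so the first row covers that arc too.

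Finally, $\phi(0.31)\approx0.0361511$, and $\Delta_\phi(0.31)<0.02582<0.02583<\gamma-\eps$. The continuation by $\phi_\Delta$ starts with slope about $0.39688$, and~\eqref{eq:fan} gives $J(0.31+)\approx-1.3\cdot10^{-4}<0$. So Lemma~\ref{lem:extend} applies.
\end{proof}

\subsection{The Upper Bound}

\begin{lemma}\label{lem:high}
For $\Gamma=0.6065$, no profile on $[0,0.41]$ is $\eps$-feasible for any $\eps>0$.
\end{lemma}

\begin{proof}
Let $\bar\phi$ be piecewise linear with $\bar\phi(0)=0$. Its slopes on $[0,0.01]$, $[0.01,0.02]$, and $[0.02,0.03]$ are $0.0051$, $0.0151$, and $0.0253$. Its further pieces end at the points $b_1,\dots,b_{10}$ of Table~\ref{tab:high}. At $0.01$, $0.02$, and $0.03$ we have $\bar\phi\ge\phi_0$.

\begin{table}[ht]
\centering
\begin{tabular}{cccccc}
\hline
$i$ & $b_i$ & slope before $b_i$ & $10^6\,(D_{\bar\phi}(b_i)-0.042\,b_i)$ & $K_i$ & $v_i$\\
\hline
1 & 0.060 & 0.0276 & 8.1 & 2.1035 & 0.0285\\
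2 & 0.105 & 0.0417 & 1.8 & 1.5687 & 0.0725\\
3 & 0.145 & 0.0623 & 4.6 & 1.3103 & 0.1303\\
4 & 0.180 & 0.0873 & 4.7 & 1.1258 & 0.1997\\
5 & 0.210 & 0.1180 & 3.4 & 0.9905 & 0.2773\\
6 & 0.235 & 0.1545 & 3.8 & 0.8949 & 0.3579\\
7 & 0.260 & 0.2003 & 2.3 & 0.8009 & 0.4558\\
8 & 0.280 & 0.2554 & 2.9 & 0.7518 & 0.5471\\
9 & 0.295 & 0.3099 & 2.7 & 0.7286 & 0.6224\\
10 & 0.308 & 0.3625 & 2.2 & 0.7111 & 0.6909\\
\hline
\end{tabular}
\caption{The certificate for $\Gamma=0.6065$.}\label{tab:high}
\end{table}

Let $h$ be computed from $\bar\phi$. Let $z_i$ and $K_i$ be the values of $z$ and $K$ at $b_i$ for the piece ending there. For $j<i$, define
\[
w_{ij}=\int_{z_j}^{z_{j+1}}\frac{(y-\bar\phi(b_i))_+}{(y-\bar\phi(b_j))\,h(y)}\dd y\ge0,
\qquad\text{and let}\qquad v_i=\frac{b_i+\sum_{j<i}w_{ij}v_j}{K_i}.
\]

Suppose that $\phi$ is $\eps$-feasible, and put $\delta_i=\phi(b_i)-\bar\phi(b_i)$. The martingale attaining equality in Lemma~\ref{lem:stage} is linear in $\phi$. So $D(b_i)$ is convex along the segment from $\bar\phi$ to $\phi$, and it lies above its tangent at $\bar\phi$.

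To compute this tangent, differentiate the first expression in~\eqref{eq:D}; the minimizer in $S_{\bar\phi}$ is unique for almost every $y$. The breakpoints $0.01$, $0.02$, and $0.03$ contribute nonnegative terms, because $\phi\le\phi_0\le\bar\phi$ there. Dropping them gives
\[
\eps b_i\ge D_\phi(b_i)\ge D_{\bar\phi}(b_i)+K_i\delta_i-\sum_{j<i}w_{ij}\delta_j .
\]
Table~\ref{tab:high} shows that $D_{\bar\phi}(b_i)\ge0.042\,b_i$. By induction, $\delta_i\le(\eps-0.042)v_i$.

Now $\bar\phi(0.308)=0.035586$, so $\Delta_{\bar\phi}(0.308)>0.02549$. Also $0.690<v_{10}<0.692$. Therefore
\[
\gamma\ge\eps+\Delta_\phi(0.308)\ge0.06749+(\eps-0.042)\Bigl(1-\frac{v_{10}}{0.692}\Bigr)\ge0.06749-0.042\cdot0.003>0.06736 .
\]
This contradicts $\gamma=1+\ln0.3935<0.06733$.
\end{proof}

\end{document}
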